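\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\oU}{\mathrm U}
\newcommand{\oO}{\mathrm O}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\m}{\mathfrak m}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rmk}{Remarks}

\begin{document}

\title[Uniqueness and automatic continuity]{Uniqueness and automatic continuity of Gan--Gross--Prasad models for Harish-Chandra modules}
\author{Claude}
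\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_n\subset G_{n+1}$ be general linear, unitary or orthogonal groups over $\R$ or $\C$. We prove that every $\g_n$-invariant pairing between Harish-Chandra modules of these two groups extends continuously to the Casselman--Wallach globalizations, as conjectured by Kobayashi, and that multiplicity one holds for Harish-Chandra modules. We prove the same for Fourier--Jacobi models of real unitary, symplectic and metaplectic groups.
\end{abstract}

\maketitle

\section{Introduction and the results}

Fix $n\geq 0$ and a diagonal matrix $\theta$ of size $n+1$ with entries $\pm1$. Put $\oU(\theta):=\{g\mid \bar g^t\theta g=\theta\}$, and let $\oO(\theta)$ be its subgroup of real matrices. Let $G_{n+1}$ be one of
\[
\GL_{n+1}(\R),\quad \GL_{n+1}(\C),\quad \oO_{n+1}(\C),\quad \oU(\theta),\quad \oO(\theta),
\]
and let $G_n$ be the group of the same series in its upper left corner. All these groups are stable under the transposition $g\mapsto g^t$, and $g\mapsto g^{-t}$ is the involution of M\oe glin--Vign\'eras--Waldspurger.

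For each such group $G$, write $K$ for the subgroup of unitary matrices, and $\g=\fk\oplus\p$ for the Cartan decomposition of the complexified Lie algebra. A Harish-Chandra module is a $(\g,K)$-module $X$ of finite length. Its Casselman--Wallach globalization is denoted by $X^\infty$. The functor $X\mapsto X^\infty$ is exact, and takes submodules to their closures (\cite[Chapter 11]{Wa}, \cite{BK}).

The following theorem is well known.

\begin{thm}[\cite{AG,SZ}]\label{known}
If $X$ and $Y$ are irreducible Harish-Chandra modules of $G_{n+1}$ and $G_n$, then $\dim\Hom_{G_n}(X^\infty,Y^\infty)\leq1$.
\end{thm}

Here the homomorphisms are continuous. We first remove this condition.

\begin{thm}\label{unique}
With $X$ and $Y$ as in Theorem \ref{known}, $\dim\Hom_{\g_n,K_n}(X,Y)\leq1$.
\end{thm}

This leaves open the possibility that the algebraic multiplicity is one while the continuous multiplicity is zero. Our main result rules it out.

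\begin{thm}\label{cont}
Let $X$ and $Y$ be any Harish-Chandra modules of $G_{n+1}$ and $G_n$. Then every $\g_n$-invariant bilinear form on $X\times Y$ extends to a continuous bilinear form on $X^\infty\times Y^\infty$.
\end{thm}

\begin{rmk}
(a) Theorem \ref{cont} was conjectured by Kobayashi \cite{Ko}. It is also the degree zero part, for these pairs, of the comparison conjecture for real spherical subgroups discussed in \cite{AGKL}.

(b) Automatic continuity is known for the nilradical of a minimal parabolic subalgebra (Casselman) and for symmetric subgroups \cite{BD}. The subgroup $G_n$ of $G_{n+1}\times G_n$ is in general of neither kind. The closest earlier result that we know is that of Frahm and \O rsted \cite{FO}. They treat spherical principal series, and their composition factors, for orthogonal and unitary groups of real rank one. Finiteness of the algebraic multiplicities is proved in \cite{KS}.

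(c) Theorem \ref{cont} passes to subgroups of finite index, such as special orthogonal groups, because a module is a summand of the restriction of the module it induces.
\end{rmk}

Now we turn to Fourier--Jacobi models. Let $\theta=\diag(1_p,-1_q)$, and let $G$ be $\oU(\theta)$ or, when $p=q$,
\[
\Sp(2p,\R)=\{g\in\oU(\theta)\mid g^t\Omega g=\Omega\},\qquad \Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Let $\omega^\infty$ be the smooth oscillator representation attached to the real symplectic space $\C^{p+q}$, respectively $\R^{2p}$. It is a representation of a double cover $\widetilde G$ of $G$. Denote by $\omega$ its Fock module.

\begin{thm}\label{fj}
Let $X$ and $Y$ be Harish-Chandra modules of $\widetilde G$.

{\rm(a)} If they are irreducible, then $\dim\Hom_{\g,\widetilde K}(X\otimes\omega,Y)\leq1$.

{\rm(b)} Every $\g$-invariant trilinear form on $X\times Y\times\omega$ extends to a continuous trilinear form on $X^\infty\times Y^\infty\times\omega^\infty$.
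\end{thm}

\begin{rmk}
(a) The continuous version of part (a) is proved in \cite{SZ}. Neither it nor Theorem \ref{known} is used below.

(b) Our method starts from Sun's paper \cite{Sun}. There, one tensors with the oscillator representation to pass to a Jacobi group, and reads off contragredients from the invariance of generalized functions under an anti-involution (\cite[Theorem D]{Sun08}). We prove an algebraic form of this invariance, Proposition \ref{inv}. It gives uniqueness. Uniqueness makes meromorphic families of continuous models rational, and the Artin--Rees lemma then gives continuity.

(c) Several other ideas are borrowed. Li--Xiao--Yu \cite{LXY} and Ge \cite{Ge} reduce the symmetry of tempered distributions to an identity modulo a moment ideal, and Section \ref{sec2} is in the same spirit. Deducing rationality from uniqueness is due to Bernstein. Families attached to open orbits are studied in \cite{Fr,GSS}. For symmetric spaces, derivatives of families are used in \cite{DS}.

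(d) We prove nothing about higher homology, models of higher corank, or Fourier--Jacobi models of general linear and complex symplectic groups.
\end{rmk}

\section{Transposition and uniqueness}\label{sec2}

\subsection{A lemma on matrices}
Let $x,y$ be complex $N\times N$ matrices, $i_1,i_2$ columns and $j_1,j_2$ rows. The group $\GL_N(\C)$ acts on such data by change of basis. Put
\[
\iota(x,y,i_1,i_2,j_1,j_2):=(x^t,\,y^t,\,-j_2^t,\,j_1^t,\,i_2^t,\,-i_1^t).
\]

\begin{lem}\label{adhm}
If $f$ is a $\GL_N(\C)$-invariant polynomial, then $f-f\circ\iota$ lies in the ideal generated by the entries of $[x,y]+i_1j_1+i_2j_2$.
\end{lem}

\begin{proof}
Assume $N\geq1$. The ideal defines the zero fiber of the moment map for a quiver with two vertices, a loop at the first, and two arrows between them. The dimension vector is $\alpha=(N,1)$. By \cite[Theorem 1.2]{CB}, this fiber is reduced and irreducible if $\alpha$ is a root and $\mathsf p(\alpha)>\sum\mathsf p(\beta_l)$ for every decomposition of $\alpha$ into two or more positive roots $\beta_l$. Here $\mathsf p$ is one minus the Tits form. The vector $\alpha$ lies in the fundamental region, and $\mathsf p(m,1)=2m$, $\mathsf p(m,0)=1$. So the sum is at most $2m+(N-m)$ for some $m<N$, and the condition holds.

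It is therefore enough to show that $\iota$ preserves a generic orbit in the fiber. We may take $x=\diag(x_a)$ with distinct entries. Let $\alpha_a,\beta_a$ be the entries of $i_1,i_2$. Generically, the diagonal equations say that the $a$-th entries of $j_1,j_2$ are $c_a\beta_a,-c_a\alpha_a$ with $c_a\neq0$. The other equations say that
\[
y_{ab}=c_b\,\frac{\beta_a\alpha_b-\alpha_a\beta_b}{x_a-x_b},\qquad a\neq b.
\]
The fraction is symmetric in $a$ and $b$. Hence $\diag(c_a)$ carries the point to its image under $\iota$.
\end{proof}

\subsection{Hecke algebras and Jacobi groups}
We treat two cases together. In the \emph{corank one case}, $G=G_{n+1}$, $H=G_n$, and $\omega=\C$ is the trivial module. In the \emph{Jacobi case}, $G$ and $\omega$ are as in Theorem \ref{fj}, and $H=\widetilde G$. Write $K_H$ and $\p_H$ for the objects attached to $H$. We view $K_\C$ and $\p$ as sets of complex matrices, and identify $\p$ with its dual by the trace form.

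We recall the Fock model in the Jacobi case. Let $L$ be the space of pairs $w=(v,\phi)$ of a column and a row with $\theta v=-v$ and $\phi\theta=\phi$. For the symplectic group we also require $\phi^t=\Omega v$. Then $v\phi\in\p$, and $\omega=\C[L]$ has the following properties.
\begin{itemize}
\item $\widetilde K$ acts by the natural action twisted by a genuine character $\delta$. Transposition lifts to $\widetilde K$ so as to fix $\delta$.
\item $Z\in\p$ acts as multiplication by $\tr(Zv\phi)$ plus an operator which lowers the degree by two.
\item There is a nondegenerate symmetric bilinear form on $\omega$ for which the adjoints of $Z\in\g$ and $k\in\widetilde K$ are $Z^t$ and $k^t$. (It is a rescaled Fischer pairing.)
\end{itemize}
The other oscillator representation is the twist of this one by $g\mapsto g^{-t}$, so nothing is lost by this choice.

Let $R$ be the Hecke algebra of $(\g,K)$, or of $(\g,\widetilde K)$ in the Jacobi case (\cite[Chapter I]{KV}). Transposition is an anti-involution of $R$. Put
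\[
\mathcal R:=R\otimes\omega\otimes\omega,\qquad (r\otimes a\otimes b)^t:=r^t\otimes b\otimes a.
\]
Let $(\h,K_H)$ act by conjugation on $R$, by the given action on the first copy of $\omega$, and through $g\mapsto g^{-t}$ on the second. In the Jacobi case $\omega\otimes\omega$ takes the place of the functions on the Heisenberg group with a fixed central character, and $\mathcal R$ that of the functions on the Jacobi group.

\begin{prp}\label{inv}
Every $(\h,K_H)$-invariant linear functional on $\mathcal R$ is invariant under transposition.
\end{prp}

\begin{proof}
Transposition induces an involution on the coinvariants of $\mathcal R$. We filter $\mathcal R$, and it suffices to show that this involution is trivial on the associated graded space of the coinvariants.

Recall that $R=\C[K_\C]\otimes_{\oU(\fk)}\oU(\g)$, with $\widetilde K$ in place of $K$ in the Jacobi case. Give $\p$ degree two and the coordinates of $L$ degree one. Then $\operatorname{gr}\mathcal R$ is the ring of regular functions of
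\[
(k,Y,w,w')\in K_\C\times\p\times L\times L,
\]
where $L=0$ in the corank one case. In the Jacobi case there is a second summand, namely $\delta$ times this ring. Since $\delta$ is fixed by conjugation and by transposition, we may ignore it.

The identities $Zk=k\,(k^{-1}Zk)$ and $(kZ)^t=k^t(k^{-t}Z^tk^t)$ give the following. An element $Z\in\p_H$ raises the degree by two, and its symbol is multiplication by $\tr(Z\mu)$, where
\[
\mu:=kYk^{-1}-Y+v\phi-\phi'^tv'^t\in\p.
\]
Transposition acts by the substitution
\begin{equation}\label{subst}
(k,Y,w,w')\mapsto(k^t,(kYk^{-1})^t,w',w).
\end{equation}
Let $\mathfrak b$ be the ideal generated by these symbols. It is generated by all entries of $\mu$ in the Jacobi case, and by those of its upper left $n\times n$ block in the corank one case. The graded space of the coinvariants is a quotient of $(\operatorname{gr}\mathcal R/\mathfrak b)^{K_H}$. So we must show that \eqref{subst} fixes every $K_H$-invariant function modulo $\mathfrak b$.

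Let $e$ be the last basis vector. The \emph{basic columns} are $e$ in the corank one case, and $v,\phi'^t$ in the Jacobi case. The \emph{basic rows} are $e^t$, respectively $\phi,v'^t$. A \emph{word} is a product of the matrices $k,k^{-1},Y$. The group $K_{H,\C}$ is a general linear or orthogonal group, or a product of two such groups. By the first fundamental theorem \cite{Pr}, its invariants are generated by
\begin{enumerate}
\item $\tr(W)$ and $\rho W\gamma$, for words $W$, basic rows $\rho$ and basic columns $\gamma$;
\item $\tr(\theta W)$, when $G$ is $\oU(\theta)$, $\oO(\theta)$ or $\Sp(2p,\R)$.
\end{enumerate}
Indeed, the transposed blocks which occur in that theorem are again blocks of $k^{\pm1}$ or $\pm Y$, and the projection to the first $n$ coordinates is $1-ee^t$. Moreover $\theta$ commutes with $k$, anticommutes with $Y$, and has the basic columns as eigenvectors.

Consider (1). In the Jacobi case put
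\[
(x,y,i_1,i_2,j_1,j_2):=(k,\,Yk^{-1},\,v,\,\phi'^t,\,\phi,\,-v'^t).
\]
In the corank one case define these variables by
\[
k=\begin{pmatrix}x&i_1\\-j_2&d\end{pmatrix},\qquad Yk^{-1}=\begin{pmatrix}y&i_2\\ j_1&d'\end{pmatrix}.
\]
In both cases $\mathfrak b$ is generated by the entries of $[x,y]+i_1j_1+i_2j_2$, and \eqref{subst} becomes $\iota$ and fixes $d$, $d'$ and the unit $\det k$. After multiplication by a power of $\det k$, a function of type (1) is an invariant polynomial in these variables, with coefficients in $\C[d,d']$. Thus Lemma \ref{adhm} applies.

Consider (2). If $W$ is a power of $k$, the function is fixed by \eqref{subst}. Otherwise put $D:=kYk^{-1}-Y$. Modulo $\mathfrak b$,
\[
D\equiv ee^tD+Dee^t-ee^tDee^t,\qquad\text{respectively}\qquad D\equiv\phi'^tv'^t-v\phi.
\]
Hence permuting the letters of $W$ changes $\tr(\theta W)$, modulo $\mathfrak b$, by a polynomial in functions of type (1). But $\tr(\theta YW')=-\tr(\theta W'Y)$. So $2\,\tr(\theta W)$ is itself congruent to such a polynomial.
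\end{proof}

\subsection{Proofs of Theorem \ref{unique} and Theorem \ref{fj}(a)}
Let $X$ be an irreducible Harish-Chandra module over $R$. By the density theorem, $R$ maps onto the space $X\otimes X^\vee$ of $K$-finite operators of finite rank, and $X$ is determined by its character $r\mapsto\tr_X(r)$. The next lemma is known (cf.\ \cite{Prz}). We deduce it by the argument of \cite{Sun}.

\begin{lem}\label{form}
There is a nondegenerate bilinear form on $X$, symmetric or skew-symmetric, with $(rx,x')=(x,r^tx')$ for all $r\in R$.
\end{lem}

\begin{proof}
The functional $r\otimes a\otimes b\mapsto\tr_X(r)\,(a,b)$ on $\mathcal R$ is invariant. By Proposition \ref{inv}, $\tr_X(r)=\tr_X(r^t)$. So $X$ is isomorphic to $X^\vee$ with $r$ acting by the dual of $r^t$. This gives the form. It is unique up to a scalar by Schur's lemma, hence symmetric or skew-symmetric.
\end{proof}

Let $Y$ be an irreducible Harish-Chandra module of $H$. It has such a form too, since $G_n$ is trivial or is the larger group of a corank one pair. The form on $X$ gives a surjection
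\[
\mathcal R\to(X\otimes\omega)\otimes(X\otimes\omega).
\]
It carries transposition to the exchange of the two factors, up to a sign $\varepsilon$.

Let $A,B\in\Hom_{\h,K_H}(X\otimes\omega,Y)$ with $A\neq0$. The functional $u\otimes u'\mapsto(Au,Bu')$ pulls back to an invariant functional on $\mathcal R$. By Proposition \ref{inv},
\[
(Au,Bu')=\varepsilon\,(Au',Bu),\qquad u,u'\in X\otimes\omega.
\]
As $A$ is surjective, $Au=0$ implies $Bu=0$. Thus $B$ factors through $A$, and it is a multiple of $A$ by Schur's lemma. This proves Theorem \ref{unique} and Theorem \ref{fj}(a).

\section{Proofs of Theorem \ref{cont} and Theorem \ref{fj}(b)}

\subsection{Families of models}
Put $\bG:=G_1\times G_2$, where $(G_1,G_2)$ now stands for $(G_{n+1},G_n)$ in the corank one case and $(\widetilde G,G)$ in the Jacobi case. Let $\bK=K_1\times K_2$ be its maximal compact subgroup, and embed $H$ diagonally. In the Jacobi case, Harish-Chandra modules of $\bG$ are assumed to be genuine.

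A \emph{model} of a Harish-Chandra module $X$ of $\bG$ is an $(\h,K_H)$-invariant bilinear form on $X\times\omega$. It is \emph{continuous} if it extends continuously to $X^\infty\times\omega^\infty$. It suffices to prove that all models are continuous. Indeed, in the corank one case the component group of $G_n$ is a finite abelian group, so an $\h$-invariant form is a sum of forms which become models after twisting $Y$ by a character. In the Jacobi case $\widetilde K$ is connected. We decompose $X$ and $Y$ into genuine and non-genuine parts, and note that the form vanishes unless exactly one factor is genuine.

Let $MAN$ be a minimal parabolic subgroup of $\bG$, and $\fa^*$ the complex dual of the Lie algebra of $A$. For an irreducible representation $\sigma$ of $M$ and $\nu\in\fa^*$, let $I(\sigma,\nu)$ be the Harish-Chandra module of the normalized principal series. We realize it on a space $I_\sigma$ of $\bK$-finite functions on $\bK$ which does not depend on $\nu$. The action is then polynomial in $\nu$.

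We use two standard facts (\cite{SV,Wa}). First, $I(\sigma,\nu)$ is irreducible for $\nu$ outside countably many proper algebraic subsets. (For orthogonal groups, restrict to the identity component. The summands are generically inequivalent and are permuted transitively.) Second, let $\mathcal Z$ be the algebra of $\bK$-invariants in the center of the enveloping algebra of $\bG$. It acts on $I(\sigma,\nu)$ through a homomorphism $\chi_\sigma:\mathcal Z\to\C[\fa^*]$, and $\C[\fa^*]$ is a finite $\mathcal Z$-module.

A \emph{family on $\sigma$} is a meromorphic function $\nu\mapsto T_\nu$ on $\fa^*$ whose value away from the poles is a continuous model of $I(\sigma,\nu)$. Meromorphic means that near each point there is a holomorphic function $d\neq0$ such that $dT$ is holomorphic on each pair of smooth vectors and is bounded by fixed continuous seminorms.

\begin{lem}[Bernstein \cite{Be}]\label{bern}
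Let $K$ be a compact linear group. Let $f_1,\dots,f_r$ be nonnegative polynomials on $K\times\R^d$, none vanishing identically on a component, and put $f=\prod f_j$. Let $\varrho$ be a complex polynomial divided by a power of $f$, with $\operatorname{Re}\varrho\leq0$. Then the tempered distribution $e^\varrho\prod f_j^{s_j}$, defined for $\operatorname{Re}s_j>0$, extends meromorphically to $s\in\C^r$.
\end{lem}

\begin{proof}
Over the field $\C(s)$, the $D$-module of all products of $e^\varrho\prod f_j^{s_j}$ with a polynomial and a power of $f^{-1}$ is holonomic, hence of finite length. So there are a nonzero $b\in\C[s]$ and a differential operator $P(s)$ with polynomial coefficients such that
\[
P(s)\Big(e^\varrho\prod f_j^{s_j+1}\Big)=b(s)\,e^\varrho\prod f_j^{s_j}.
\]
For large $\operatorname{Re}s_j$ this holds as an identity of distributions. Iterating it gives the continuation.
\end{proof}

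\subsection{Existence of one family}

\begin{lem}\label{base}
There is a nonzero family on some $\sigma_0$.
\end{lem}

\begin{proof}[Proof in the corank one case]
For unitary and orthogonal groups, let $x_1,\dots,x_a$ and $y_1,\dots,y_b$ span the maximal isotropic flags which define the minimal parabolic subgroups of $G_{n+1}$ and $G_n$. Then $b\leq a\leq b+1$. For general linear groups take $a=n+1$ and $b=n$, let the $y_l$ be linear forms, and read $e$ below as the last coordinate function.

For $(g_1,g_2)\in\bG$ and each $i$, pair the vectors $g_1^{-1}x_1,\dots,g_1^{-1}x_i$ with
\[
g_2^{-1}y_1,\dots,g_2^{-1}y_i\quad(i\leq b),\qquad\text{or with}\qquad g_2^{-1}y_1,\dots,g_2^{-1}y_{i-1},e\quad(i\leq a).
\]
The squared absolute values of the resulting determinants are $a+b$ polynomials $f_j$ on $\bG$. They are right $H$-invariant and left $MN$-invariant. Their $A$-weights are linearly independent, so they form a basis of $\fa^*$.

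Each $f_j$ is nonzero. For general linear groups this is clear. Otherwise use Witt's theorem: for the first kind take an isotropic space dual to $y_1,\dots,y_i$. For the second take one dual to $y_1,\dots,y_{i-1}$ and orthogonal to $e$, and add an isotropic vector which is orthogonal to these two spaces but not to $e$.

Moreover $\bG=M\bG^\circ H$. For orthogonal groups this holds because $M$ contains the sign changes of the hyperbolic planes and the orthogonal groups of the two anisotropic kernels, one of which is nonzero. So no $f_j$ vanishes identically on a component.

For $\operatorname{Re}s_j>0$, the function $\prod f_j^{s_j}$ is a continuous $H$-fixed vector in the dual of $I(1,\nu)^\infty$, where $s$ is a system of affine coordinates of $\nu$. Lemma \ref{bern}, with $d=0$ and $\varrho=0$, finishes the proof.
\end{proof}

\begin{proof}[Proof in the Jacobi case]
Write the natural module of $G$ as $\mathcal X\oplus V_0\oplus\mathcal X^*$, with $\mathcal X$ maximal isotropic of dimension $r$ and $V_0$ anisotropic. Let $M_1A_1N_1$ be the stabilizer of a full flag in $\mathcal X$, and $N_1^-$ the opposite unipotent group. We take $MAN=\widetilde M_1A_1N_1\times M_1A_1N_1^-$.

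The group $N_1$ acts trivially on $\mathcal X^\perp/\mathcal X$, so it preserves a real Lagrangian containing $\mathcal X$. In the corresponding Schr\"odinger model, $\omega^\infty$ is the Schwartz space in variables $y=(y_1,\dots,y_r,y_0)\in\mathcal X^*\times\R^{\dim_\C V_0}$, and
\[
(n\varphi)(y)=e^{iq_n(y)}\varphi(u_ny),\qquad n\in N_1.
\]
Here $q_n$ is a real quadratic form and $u_n$ is unipotent, and both are polynomial in $n$. For $\operatorname{Re}t_j>0$ put
\[
\Lambda_t(\varphi):=\int\varphi(y)\,|y_1|^{2t_1}\cdots|y_r|^{2t_r}e^{-\pi|y_0|^2}\,dy,
\]
with coordinates chosen so that the Gaussian is the vacuum vector for $V_0$. This functional transforms under $\widetilde M_1$ by a genuine character. It transforms under $A_1$ by a character which determines $t$.

Let $F_1$ be a smooth vector induced from the inverse character of $\widetilde M_1$, with parameter $\nu_1$. Let $F_2$ be a smooth vector in the spherical principal series with parameter $\nu_2$. For the appropriate $t=t(\nu_1+\nu_2)$, the integral
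\[
\xi_\nu:=\int_{M_1A_1\backslash G}F_1(h)F_2(h)\Lambda_t(h\varphi)\,dh=\int_{N_1\times K}F_1(k)F_2(nk)\Lambda_t(nk\varphi)\,dn\,dk
\]
is $H$-invariant whenever it converges absolutely.

Let $\Delta_1,\dots,\Delta_r$ be the squared absolute values of the principal minors attached to the flag, and $\Delta$ their product. Every $\kappa\in K$ with $\Delta(\kappa)\neq0$ has a decomposition $\kappa=n^-ma\,n(\kappa)$. The coordinates of $a$ are products of powers of the $\Delta_j$, and $n(\kappa)$ is a polynomial divided by a power of $\Delta$. Substitute $n=n(\kappa)$, and then replace $y$ by $u_n^{-1}y$. We obtain
\[
\xi_\nu=\int\Phi(\kappa,y)\,e^{\varrho}\prod_j\Delta_j^{s_j}p_j^{t_j}\,d\kappa\,dy,\qquad
\Phi(\kappa,y)=\int_KF_1(k)F_2(\kappa k)(k\varphi)(y)\,dk.
\]
Here $p_j$ is the polynomial $\Delta^m|(u_n^{-1}y)_j|^2$ for a large $m$, the function $\varrho$ is as in Lemma \ref{bern}, and $(s,t)$ is a system of affine coordinates of $\nu=(\nu_1,\nu_2)$.

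The function $\Phi$ is a Schwartz function depending continuously on $(F_1,F_2,\varphi)$. So the integral converges absolutely when $s_j$ and $t_j$ have positive real parts, and it continues meromorphically by Lemma \ref{bern}. It is nonzero, as one sees by concentrating $F_1$ and $F_2$ at the base point.
\end{proof}

\subsection{Families separate coinvariants}
Let $\tau$ be a finite-dimensional representation of $\bK$, genuine in the Jacobi case. Put
\[
P:=\oU(\g_1\oplus\g_2)\otimes_{\oU(\fk_1\oplus\fk_2)}\tau,\qquad C:=(P\otimes\omega)_{\h,K_H}.
\]
The space of coinvariants $C$ is a $\mathcal Z$-module. A $\bK$-map $\varphi:\tau\to I_\sigma$ extends to homomorphisms $\varphi_\nu:P\to I(\sigma,\nu)$, polynomial in $\nu$. Thus for $u\in C$ and a family $T$ on $\sigma$ we have a meromorphic function $T_\nu(\varphi_\nu u)$.

\begin{lem}\label{sep}
If $u\neq0$, then $T_\nu(\varphi_\nu u)$ is not identically zero for some $\sigma$, $\varphi$ and $T$.
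\end{lem}

\begin{proof}
Let $\xi$ be the family of Lemma \ref{base}. Fix $\nu_0$ at which it is holomorphic and nonzero. We multiply $\xi$ by polynomial functions on the Jacobi group, as follows.

Let $\mathcal W$ be the Weyl algebra acting on $\omega$, with $\mathcal W=\C$ in the corank one case. Then $\omega$ is a simple $\mathcal W$-module. Let $\mathcal O$ be the ring of polynomial functions on the linear group $G$. The group $\bG$ acts on $\mathcal O\otimes\mathcal W$ by
\[
(g_1,g_2)(p\otimes D)=p(g_2^{-1}\,\cdot\,g_1)\otimes g_2Dg_2^{-1}.
\]
This is a union of finite-dimensional algebraic representations $F$. On $I(\sigma_0,\nu)\otimes F$ we have the continuous model
\[
\Xi_\nu(x\otimes p\otimes D,\,a):=p(1)\,\xi_\nu(x,Da).
\]

\emph{Step 1: $\Xi_{\nu_0}(\varphi_{\nu_0}u)\neq0$ for some $F$ and some $\bK$-map $\varphi:\tau\to I_{\sigma_0}\otimes F$.}

We have $\p_1\oplus\p_2=\p_H\oplus\p_1$. By the Poincar\'e--Birkhoff--Witt theorem, $u$ is represented by a nonzero $K_H$-invariant element of $S(\p_1)\otimes\tau\otimes\omega_0$. Here $S(\p_1)$ is embedded by symmetrization, and $\omega_0\subset\omega$ is finite-dimensional and $K_H$-stable.

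Let $\mathcal E$ be the space of smooth functions $G_1\to\omega_0^*$, genuine in the Jacobi case. Let $K_1$ act on it by right translation. Let $K_2$ act by left translation together with the action on $\omega_0^*$. Taking matrix coefficients of $\Xi_{\nu_0}$ along $G_1$ gives a $\bK$-map $I_{\sigma_0}\otimes\mathcal O\otimes\mathcal W\to\mathcal E$, namely
\begin{equation}\label{mc}
x\otimes p\otimes D\ \mapsto\ \Big(g\mapsto p(g)\,\xi_{\nu_0}\big((g,1)x,\,D\,\cdot\,\big)\Big).
\end{equation}
Any $\bK$-map $\tau\to\mathcal E$ pairs with $u$ by differentiation at the identity. If it is the composite of $\varphi$ and \eqref{mc}, the result is $\Xi_{\nu_0}(\varphi_{\nu_0}u)$.

Some $\bK$-map $\tau\to\mathcal E$ pairs nontrivially with $u$. To see this, choose a $K_H$-equivariant polynomial map $\Psi:\p_1\to(\tau\otimes\omega_0)^*$ which pairs nontrivially with $u$. Then send $v\in\tau$ to the function $\exp(Y)k\mapsto\Psi(Y)((k,1)v\otimes\cdot\,)$.

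Since $\omega$ is simple over $\mathcal W$ and $\xi_{\nu_0}\neq0$, the values of the functions \eqref{mc} with $p=1$ span $\omega_0^*$ at every point. So on a compact set, every element of $\mathcal E$ is a finite combination of them with smooth coefficients defined on $G$. These coefficients may be approximated by polynomials, together with any finite number of derivatives. Thus the image of \eqref{mc} is dense in $\mathcal E$. Approximate the above map $\tau\to\mathcal E$ by a linear map into this image, and average over $\bK$. This proves Step 1.

\emph{Step 2: splitting the tensor product.}

Let $F_\lambda$ be the $A$-weight spaces of $F$. As a $\bK$-module, $I_{\sigma_0}\otimes F=\bigoplus_\lambda I_{\sigma_0\otimes F_\lambda}$. For a suitable ordering of the weights the action is triangular, with diagonal terms $I(\sigma_0\otimes F_\lambda,\nu+\lambda)$. Each of these is a direct sum of principal series.

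The infinitesimal characters belonging to different $\lambda$ are different as functions of $\nu$. For otherwise a single element of the Weyl group, extended by the automorphisms coming from $\bK$, would match the parameters for all $\nu$. It would fix $\fa^*$ pointwise and preserve its orthogonal complement, forcing the two weights to be equal.

Hence there are elements $e_\lambda\in\mathcal Z\otimes\C(\fa^*)$ which act on $I(\sigma_0,\nu)\otimes F$ as the projectors onto the corresponding sums of generalized eigenspaces. The restriction of $e_\lambda$ to $I_{\sigma_0\otimes F_\lambda}$ is an intertwining operator from $I(\sigma_0\otimes F_\lambda,\nu+\lambda)$. It is rational in $\nu$ and continuous on smooth vectors. The sum of these operators is unitriangular, so it has a rational inverse.

Composing $\Xi_\nu$ with these operators gives families on irreducible representations of $M$, up to a shift of $\nu$. The nonzero function $\Xi_\nu(\varphi_\nu u)$ is a combination, with rational coefficients, of functions of the kind in the lemma. So one of those is nonzero.
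\end{proof}

\subsection{Families are rational}
This is where uniqueness enters.

\begin{lem}\label{rat}
Let $T$ be a nonzero family on $\sigma$, and $S$ a finite subset of $\fa^*$. There is a nonzero meromorphic multiple $\ell$ of $T$ with the following properties.
\begin{enumerate}
\item Every family on $\sigma$ is a meromorphic multiple of $\ell$.
\item For all $v\in I_\sigma\otimes\omega$, the function $\ell_\nu(v)$ is rational, and regular at the points of $S$.
\item The Taylor coefficients of $\ell$ at the points of $S$ are continuous bilinear forms.
\end{enumerate}
\end{lem}

\begin{proof}
The coinvariants of $I_\sigma\otimes\omega\otimes\C(\fa^*)$ have dimension at most one over $\C(\fa^*)$. For two independent functionals would involve only countably many rational functions. They would specialize to two independent models of an irreducible $I(\sigma,\nu)$, contradicting Theorem \ref{unique} or Theorem \ref{fj}(a).

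Choose $v_0$ with $T(v_0)\neq0$, and put $\ell:=T/T(v_0)$. Then (1) holds, and all $\ell(v)$ are rational.

Near a point of $S$ we have $e\ell=T'$. Here $e\neq0$ is a holomorphic germ, and $T'$ is holomorphic with continuous Taylor coefficients. The ring of holomorphic germs is Noetherian. So the module generated over it by all $\ell(v)$, which lies in the module generated by $e^{-1}$, is generated by finitely many of them. Multiply $\ell$ by a common denominator of these, for each point of $S$. Then (2) holds, and we still have identities $e\ell=T'$ of the same kind.

Let $Q$ be the quotient of the space of all bilinear forms on $I_\sigma\times\omega$ by the continuous ones. The Taylor series of $\ell$ gives a formal power series with coefficients in $Q$, and it is annihilated by $e\neq0$. So it is zero, which proves (3).
\end{proof}

\subsection{End of the proof}
Let $\eta$ be a model of a Harish-Chandra module $X$ of $\bG$. Decomposing $X$, we may assume that $\m^kX=0$ for a maximal ideal $\m$ of $\mathcal Z$. Choose a finite-dimensional $\bK$-stable subspace $\tau$ which generates $X$. Then $P$ maps onto $X$, and $\eta$ gives a functional on $C/\m^kC$.

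Only finitely many $\sigma$ have $\Hom_\bK(\tau,I_\sigma)\neq0$. For each of them which carries a nonzero family, let $S_\sigma$ be the finite set of points of $\fa^*$ lying over $\m$ under $\chi_\sigma$. Let $\ell^\sigma$ be given by Lemma \ref{rat} for $S=S_\sigma$, and let $\varphi$ run over a basis of $\Hom_\bK(\tau,I_\sigma)$. The map
\[
C\to\bigoplus_{\sigma,\varphi}\C(\fa^*),\qquad u\mapsto\big(\ell^\sigma_\nu(\varphi_\nu u)\big)_{\sigma,\varphi}
\]
is $\mathcal Z$-linear, where $\mathcal Z$ acts through the $\chi_\sigma$. It is injective by Lemma \ref{sep} and Lemma \ref{rat}(1).

Localize at $\m$. Since $\chi_\sigma$ is finite, the summands with $S_\sigma$ empty become zero. For the others, $\C[\fa^*]_\m$ is the ring of rational functions regular on $S_\sigma$. By Lemma \ref{rat}(2) we get an embedding
\[
C_\m\hookrightarrow E:=\bigoplus_{\sigma,\varphi}\C[\fa^*]_\m
\]
into a finite $\mathcal Z_\m$-module. By the Artin--Rees lemma, $C_\m\cap\m^jE\subset\m^kC_\m$ for some $j$. So $\eta$ is the restriction of a functional on $E/\m^jE$. That is, there are finitely many differential operators $D_l$ with constant coefficients, and points $\nu_l\in S_{\sigma_l}$, such that
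\begin{equation}\label{der}
\eta(u)=\sum_lD_l\big[\ell^{\sigma_l}_\nu(\varphi_{l,\nu}u)\big]_{\nu=\nu_l},\qquad u\in P\otimes\omega.
\end{equation}

Let $\mathfrak n_l$ be a power of the maximal ideal of $\nu_l$, of exponent greater than the order of $D_l$. Put
\[
J:=\bigoplus_lI_{\sigma_l}\otimes\big(\C[\fa^*]/\mathfrak n_l\big).
\]
This is the Harish-Chandra module of a representation induced from a finite-dimensional one, and $J^\infty$ is obtained by replacing each $I_{\sigma_l}$ by $I_{\sigma_l}^\infty$. The maps $\varphi_{l,\nu}$ define a homomorphism $P\to J$. By Lemma \ref{rat}(3), the right hand side of \eqref{der} is the pullback of a continuous bilinear form on $J^\infty\times\omega^\infty$.

Let $P'$ be the image of $P$ in $J\oplus X$, and $P''$ the kernel of the surjection $P'\to X$. Both are Harish-Chandra modules. Pulling back along $P'^\infty\to J^\infty$, we get a continuous bilinear form on $P'^\infty\times\omega^\infty$ which agrees with the pullback of $\eta$ on $P'\times\omega$. It vanishes on $P''\times\omega$, hence on $P''^\infty\times\omega^\infty$. Since $X^\infty=P'^\infty/P''^\infty$, it descends to a continuous extension of $\eta$. This proves Theorem \ref{cont} and Theorem \ref{fj}(b).

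\end{document}
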